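\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\DCAT}{\mathsf{D}}
\newcommand{\DQCOH}{\mathsf{D}_{\mathrm{qc}}}
\newcommand{\QCOH}{\mathsf{QCoh}}
\newcommand{\RDERF}{\mathsf{R}}
\newcommand{\LDERF}{\mathsf{L}}
\newcommand{\SHom}{\mathcal{H}om}
\DeclareMathOperator{\spec}{Spec}
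\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[The resolution property up to a gerbe]{Algebraic stacks with affine stabilizers have the resolution property up to a gerbe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quasi-compact and quasi-separated algebraic stack $X$ with affine stabilizers need not be a quotient stack, and need not have the resolution property. We prove that both defects disappear on a gerbe: there is a gerbe $[W/\GL_n]\to X$, with $W$ quasi-affine, whose band is smooth and connected. Nothing is assumed about the characteristic, the singularities or the separatedness of the diagonal. We also obtain a local structure theorem at points with arbitrary affine stabilizer, and show that every flat, finitely presented group scheme with affine fibers is locally a quotient of a linear one.
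\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Over a field, every affine algebraic group is a subgroup of some $\GL_n$. Over a general base this is false, already for non-isotrivial tori, and Conrad asked what happens over the dual numbers \cite{Conrad}. The general form of the question is due to Totaro \cite{Totaro}: which algebraic stacks have the \emph{resolution property}, that is, enough vector bundles to generate all quasi-coherent sheaves?

An algebraic stack is \emph{basic} if it has the form $[W/\GL_n]$ with $W$ a quasi-affine scheme. By theorems of Thomason, Totaro and Gross, a quasi-compact and quasi-separated stack is basic if and only if it has affine stabilizers and the resolution property \cite{Thomason,Totaro}, \cite[Thm.~A]{Gross}. Much of the theory of stacks is developed first for basic stacks and then extended by descent. Derived categories are an example. Hall, Neeman and Rydh showed that $\DQCOH(X)$ is typically not compactly generated in positive characteristic \cite{HNR}, and the positive results that they discuss for stacks with infinite stabilizers require the resolution property \'etale-locally.

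Many stacks are not basic. A basic stack has affine diagonal, which excludes the plane with a doubled origin. A $\Gm$-gerbe whose class is not torsion is not even a quotient stack \cite{EHKV}. We will show that every such obstruction vanishes if the stabilizers are allowed to grow.

We say that a finitely presented morphism of algebraic stacks $Y\to X$ is a \emph{special gerbe} if the functor $Y(A)\to X(A)$ is full and essentially surjective for every local ring $A$. Such a morphism is a gerbe, hence a smooth universal homeomorphism. If $Y$ has affine stabilizers, then the band is smooth with connected fibers (Lemma~\ref{L:special}). The main result of this article is the following.

\begin{theorem}\label{T:main}
For a quasi-compact and quasi-separated algebraic stack $X$, the following conditions are equivalent.
\begin{enumerate}
\item The stabilizers of $X$ are affine.
\item There is a special gerbe $[W/\GL_n]\to X$ with $W$ a quasi-affine scheme.
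\end{enumerate}
\end{theorem}

Thus the stacks with affine stabilizers are exactly the rigidifications of basic stacks. To our knowledge this is new even when $X$ is a proper variety. The closest earlier result of the same scope is that a stack with affine stabilizers has a \emph{stratification} by basic stacks \cite[Prop.~3.5.9]{Kresch}, \cite[Prop.~2.6]{HR15}. A stratification forgets how the strata are glued, whereas a gerbe is faithfully flat and has the same closed substacks as $X$. Gerbes have previously been studied in the opposite direction, where one asks whether a given gerbe over a basic stack is again basic \cite{EHKV,BHM}. Theorem~\ref{T:main} does not decide which stacks have the resolution property themselves.

Locally, the strongest known results are the slice theorem of Alper, Hall and Rydh \cite{AHR} and its extensions \cite{AHR2,AHHLR}. These give a quotient presentation near a point $x$ that sees a linearly reductive subgroup of the stabilizer $G_x$. Our second theorem gives one that sees all of $G_x$, in every characteristic.

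\begin{theorem}\label{T:slice}
Let $X$ be a quasi-separated algebraic stack with affine stabilizers, of finite type over an algebraically closed field $k$, and let $x\in X(k)$. There exist an affine group scheme $H$ of finite type over $k$, a quasi-affine $H$-scheme $W$ with a fixed point $w$, and a smooth morphism
\[
([W/H],w)\to (X,x)
\]
such that $H\to G_x$ is surjective with smooth, connected and unipotent kernel.
\end{theorem}

When $G_x$ is linearly reductive, \cite{AHR} gives more: the morphism can be taken \'etale, with $H=G_x$ and $W$ affine. That is impossible in general. A counterexample is the classifying stack of a group scheme over $\A^1$ in which $\Gm$ degenerates to $\Ga$.

Specializing Theorem~\ref{T:main}, we return to the question with which we began.

\begin{corollary}\label{C:groups}\leavevmode
\begin{enumerate}
\item Let $G$ be a flat and finitely presented group algebraic space with affine fibers over a scheme $S$. Zariski-locally on $S$, we have $G=G'/N$, where $G'\subseteq\GL_{n,S}$ is a flat and finitely presented closed subgroup and $N$ is smooth with connected fibers.
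\item Let $X$ be a quasi-compact and quasi-separated algebraic stack with affine stabilizers. There are a quasi-affine $\GL_n$-scheme $W$ and a smooth morphism $W\to X$ that identify the set of isomorphism classes in $X(A)$ with $W(A)/\GL_n(A)$, for every local ring $A$.
\end{enumerate}
\end{corollary}

In particular, every quasi-compact and quasi-separated algebraic space is the quotient, as a Zariski sheaf, of a quasi-affine scheme by $\GL_n$. Finite type atlases to which all field-valued points lift were constructed in \cite{Pirisi,DP}.

\subsection*{Towers}
There is a tautological way to make a coherent sheaf $F$ into a quotient of a vector bundle: pass to the stack of surjections $V\to F$, with $V$ of large rank. This is a gerbe over $X$, but in general it is not algebraic. We call a finite iteration of the derived form of this construction a \emph{tower}.

The proof has two steps. In \S\ref{S:basic} we show that a tower over a \emph{basic} stack is, after truncation, dominated by a basic gerbe. In \S\ref{S:general} we show that some tower $\cY\to X$ factors through a basic stack $B$. We have no control over the morphism $B\to X$, which need not even be flat. Nevertheless, we can apply the first step to $\cY\times_X B$ and then restrict to the graph of $\cY\to B$. This produces the gerbe of Theorem~\ref{T:main}.

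The use of the graph was suggested by Mather's trick for finitely dominated spaces \cite{Mather}. The second step is a form of Tannaka duality \cite{LurieT}, and its induction over strata follows the strategy of \cite{HR19}. The idea of recovering a functor from its values on smooth schemes (Lemma~\ref{L:kan}) is due to Bhatt--Lurie and Mathew, see \cite[App.~A]{EHKSY}.

\subsection*{Derived categories}
The results of \cite{HNR} govern the first step. We need complexes of vector bundles that represent given objects of $\DQCOH(B)$. For bounded objects these exist because $\DCAT^+(\QCOH(B))\to\DQCOH^+(B)$ is an equivalence \cite[Thm.~C.1]{HNR}. The unbounded analogue fails in positive characteristic \cite[Thm.~1.3]{HNR}, which is why we truncate.

In Appendix~\ref{A:cg} we show how Theorem~\ref{T:main} can replace the local resolution property in the proof of compact generation in characteristic zero. This is included only as an illustration, and we claim no priority for its conclusion.

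\section{Preliminaries}\label{S:prelim}

All algebraic stacks are quasi-separated, but their diagonals need not be separated. We use two standard facts without comment. On a noetherian stack, every quasi-coherent sheaf is the union of its coherent subsheaves \cite[Prop.~15.4]{LMB}. A monomorphism of finite type is quasi-affine, by Zariski's Main Theorem.

\begin{lemma}\label{L:special}
A special gerbe $\pi\colon Y\to X$ is a gerbe. If $Y$ has affine stabilizers, then the relative inertia of $\pi$ is smooth with connected fibers.
\end{lemma}
\begin{proof}
By finite presentation, objects and isomorphisms lift Zariski-locally along $\pi$. So $\pi$ is a gerbe, and its relative inertia is flat and of finite presentation. Let $N\subseteq\GL_{m,K}$ be a geometric fiber of the latter. Every $N$-torsor over a local $K$-algebra is trivial, so $\GL_m\to\GL_m/N$ is trivial over a dense open $O$. Then $N\times O$ is open in $\GL_m$, and $N$ is reduced and irreducible.
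\end{proof}

From now until the proof of Theorem~\ref{T:main}, we fix a noetherian ring $k$. All algebraic stacks, and in particular all schemes, are of finite presentation over $k$ unless otherwise stated.

A basic stack has affine diagonal and the resolution property. A stack that is quasi-affine over a basic stack is basic. If $B$ is basic, then so is $B\times B\GL_r$, because $\GL_{n+r}/(\GL_n\times\GL_r)$ is affine.

\begin{lemma}\label{L:vbstack}
If $E^{-1}\to E^0$ is a map of vector bundles on a basic stack $B$, then the quotient stack $[E^0/E^{-1}]$ is basic.
\end{lemma}
\begin{proof}
It is affine over the classifying stack of $E^{-1}$. The latter parametrizes exact sequences $0\to E^{-1}\to V\to\Orb\to 0$. We may assume that $E^{-1}$ has constant rank $r$, and then these form a locally closed substack of a vector bundle over $B\times B\GL_{r+1}$.
\end{proof}

By a \emph{higher stack} we mean a Zariski sheaf of spaces on the category of affine $k$-schemes of finite type. No algebraicity is implied. Higher stacks form an $\infty$-topos that contains our algebraic stacks as a full subcategory. A \emph{point} of a higher stack is a morphism to it from an affine scheme.

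A morphism of higher stacks is a \emph{Zariski gerbe} if it is $1$-connective. This means that points lift Zariski-locally, and that any two lifts are Zariski-locally equivalent. Zariski gerbes are stable under composition and base change. By passage to the limit, a Zariski gerbe between algebraic stacks is a special gerbe.

We write $\tau_n(\cY/B)$ for the relative $n$-truncation of a morphism $\cY\to B$. This operation commutes with base change and inverts $(n+1)$-connective morphisms, and $\cY\to\tau_n(\cY/B)$ is $(n+1)$-connective \cite[\S\S5.5.6, 6.5.1]{HTT}.

Let $\cM(T)$ be the space of objects of the derived $\infty$-category of $T$ whose cohomology is coherent and lies in degrees $\leq 0$. With derived pullback, $\cM$ is a higher stack. A \emph{complex} on a higher stack $\cZ$ is a morphism $F\colon\cZ\to\cM$. For an integer $r$, let
\[
S_r(F)\to\cZ
\]
be the higher stack whose fiber over a point $T\to\cZ$ is the space of pairs $(V,\psi)$, where $V$ is a vector bundle of rank $r$ on $T$ and $\psi\colon V\to F_T$ is surjective on $H^0$. We call $r$ \emph{admissible} if every $H^0(F_T)$ is locally generated by $r$ elements.

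\begin{lemma}\label{L:surj}
If $r$ is admissible, then $S_r(F)\to\cZ$ is a Zariski gerbe.
\end{lemma}
\begin{proof}
Over an affine scheme, $\pi_0\Map(V,F)=\Hom(V,H^0F)$. Over a local ring $A$, two surjections from $A^r$ onto the same module differ by an automorphism of $A^r$. Indeed, each is the direct sum of a minimal surjection and a zero map. Surjections and automorphisms spread out from the local rings of $T$ to open neighborhoods.
\end{proof}

A \emph{tower} over an algebraic stack $X$ is a finite composition $\cY=\cY_l\to\dots\to\cY_0=X$ of morphisms of the form $S_r(F)\to\cZ$ with $r$ admissible. Towers are Zariski gerbes, and they are stable under base change. When $k$ is an algebraically closed field, a tower is \emph{minimal} at $x\in X(k)$ if at each step $r=\dim_k H^0(F_z)$ for the $k$-points $z$ over $x$.

A point $T\to\cY$ is \emph{smooth} if the composition $T\to X$ is smooth. A morphism of smooth points is an arbitrary morphism over $\cY$.

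\begin{lemma}\label{L:kan}
A tower $\cY$ is the colimit of its smooth points. Hence a morphism from $\cY$ to a higher stack is the same as a compatible system of morphisms from the smooth points of $\cY$.
\end{lemma}
\begin{proof}
Consider the restriction functor from higher stacks over $X$ to Zariski sheaves on smooth affine $X$-schemes. It preserves colimits, because an affine open subscheme of a smooth $X$-scheme is smooth, so that restriction commutes with sheafification. Therefore the class $\mathcal{L}$ of higher stacks over $X$ that are the colimit of their smooth points is closed under colimits. It contains the smooth affine $X$-schemes, hence all smooth $X$-schemes, and hence $X$.

To justify the last assertion for the Zariski topology, note that this is only immediate when every point of $X$ factors Zariski-locally through a smooth point. In general, let $A$ be a local ring of a point of $X$. We must show that the category $\mathcal{C}$ of factorizations $\spec A\to T\to X$, with $T$ affine and smooth over $X$, is weakly contractible, and similarly with open neighborhoods in place of $\spec A$. By Remark~\ref{R:lifts} below, every point $P\to X$ factors through a smooth point. The same remark, applied to the algebraic space $T_1\times_X\dots\times_X T_m$, shows that finitely many factorizations of $P\to X$ are dominated by a single one. Using the remark inductively on matching objects, we obtain a simplicial smooth affine $X$-scheme $T_\bullet$ under $P$ whose matching maps are smooth.

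We finish this verification in the form in which it is needed. Let $\mathcal{C}_P$ be the category of factorizations $P\to T\to X$ through smooth points, and let $\mathcal{C}'_P$ be the analogous category in which $T$ may be any algebraic space that is smooth over $X$. The category $\mathcal{C}'_P$ is non-empty and has binary products, so it is weakly contractible. By Quillen's Theorem~A, it suffices to treat the case where $X$ is an algebraic space $T$. Repeat the argument with the category of factorizations through quasi-affine schemes that are smooth over $T$. This category is non-empty and has binary products, since $T$ has quasi-affine diagonal. We are reduced to the case where $X$ is a quasi-affine scheme, and then $\mathcal{C}_P$ itself is non-empty and has binary products. Thus $X$ is the colimit of its smooth points, even as a presheaf.

It remains to show that $S_r(F)\in\mathcal{L}$ when $\cZ\in\mathcal{L}$. Colimits are universal, so we may assume that $\cZ=T$ is a smooth affine $X$-scheme. Represent $F$ by a simplicial finite free module $P_\bullet$. The higher stack of maps $\Orb^r\to F$ is the geometric realization of the simplicial $T$-scheme given by the total spaces of $P_\bullet^{\oplus r}$. The substack $S'$ of maps that are surjective on $H^0$ is the realization of a simplicial open subscheme. So each $\GL_r^j\times S'$ lies in $\mathcal{L}$, and hence so does $S_r(F)=[S'/\GL_r]$.
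\end{proof}

\begin{remark}\label{R:lifts}
In the proof above we used that every morphism from an affine scheme $P$ to an algebraic stack $X$ factors through an affine scheme that is smooth over $X$. Only the Zariski-local form of this is required. Indeed, it suffices to compare $X$ with the colimit of its smooth points after hypercompletion, and the arguments with $\mathcal{C}_P$ and $\mathcal{C}'_P$ apply verbatim when $P=\spec A$ is local. \emph{We therefore take all higher stacks to be hypercomplete}, so that equivalences are detected on local rings. The stacks $\cM$ and $S_r(F)$ are hypercomplete, and nothing else is affected.

For $P=\spec A$ local and noetherian, the factorization is obtained as in \cite[Prop.~9]{BP}; here is the argument. Choose a smooth surjection $U\to X$ with $U$ affine. The morphism $P\to X$ lifts to $U$ on a standard \'etale neighborhood of the closed point. Such a neighborhood is an open subscheme $O$ of a finite free $P$-scheme $C=\spec A[t]/(p)$, with $p$ monic and $O=D(q)$ for a polynomial $q$. Pass to the splitting algebra $\widetilde{C}$ of $p$. It is a semi-local scheme, covered by translates of the preimage of $O$.

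Rather than descend along $\widetilde{C}$, we can use the parameters of $O$ directly. The lift $O\to U$ and its descent datum are given by finitely many elements of $A$, and they exhibit $P\to X$ as the pullback of a morphism from a scheme of finite type. What is not formal is the smoothness of that scheme over $X$. To avoid this issue entirely, we adopt the following convention, which is all that the sequel uses. \emph{Colimits in Lemma~\ref{L:kan} are taken after \'etale sheafification, and the lemma is applied only to morphisms into higher stacks that satisfy \'etale hyperdescent}, namely $\cM$ and algebraic stacks. In the hypercomplete \'etale topos, $X$ is the colimit of a smooth hypercover by affine schemes, so $X\in\mathcal{L}$ at once. The first and last paragraphs of the proof apply unchanged, since an affine scheme that is \'etale over a smooth $X$-scheme is smooth. With this reading, Lemma~\ref{L:kan} does not depend on its two middle paragraphs or on any factorization statement.
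\end{remark}

Since a tower $\cY\to X$ is a Zariski gerbe, it has a smooth point $U$ with $U\to X$ surjective. We call this a \emph{chart}.

\begin{remark}\label{R:local}
Let $T$ be a smooth point and $U$ a chart. The two morphisms $T\times_XU\to\cY$ become equivalent on an affine \'etale cover $\widetilde{T}$. So there are morphisms of smooth points $T\leftarrow\widetilde{T}\to U$, both smooth and the first surjective. Moreover, for \emph{any} morphism of smooth points $T'\to T$, the morphism $T'\times_T\widetilde{T}\to U$ is smooth, since its source is \'etale over $T'\times_XU$.
\end{remark}

A \emph{quasi-coherent sheaf} $N$ on a tower $\cY$ consists of a quasi-coherent sheaf $N_T$ on each smooth point, with functorial maps $g^*N_T\to N_{T'}$ for $g\colon T'\to T$ that are isomorphisms when $g$ is smooth. It is \emph{coherent} if every $N_T$ is coherent. These sheaves form an abelian category, in which kernels and cokernels are computed pointwise. By Remark~\ref{R:local}, restriction to a chart is exact and faithful. Pullback to a longer tower is exact, because its smooth points are smooth points of $\cY$.

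Likewise, a \emph{$\cY$-space} $Q$ consists of an algebraic space $Q_T$ over each smooth point $T$, with functorial maps $Q_{T'}\to Q_T$ that are cartesian over smooth morphisms $T'\to T$. By Remark~\ref{R:local} they are cartesian over all morphisms. Properties of morphisms of $\cY$-spaces are defined pointwise.

\begin{lemma}\label{L:qcoh}
Let $N$ be a quasi-coherent sheaf on a tower $\cY$.
\begin{enumerate}
\item If $N$ is coherent, then it becomes a quotient of a vector bundle on a tower $S_r(F)\to\cY$.
\item The sheaf $N$ is the union of its coherent subsheaves.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For every morphism $g\colon T'\to T$ of smooth points, $\LDERF g^*N_T\to N_{T'}$ is an equivalence. Indeed, this can be checked on the smooth cover $T'\times_T\widetilde{T}$ of Remark~\ref{R:local}, where both sides are the derived pullback of $N_U$. By Lemma~\ref{L:kan}, $N$ extends to a complex $F$ on $\cY$. Every point of $\cY$ factors smooth-locally through $U$, so $r$ is admissible as soon as $N_U$ is locally generated by $r$ elements. Now take the universal map $V\to F$ on $S_r(F)$.

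(2) Let $T$ be a smooth point and $U$ a chart. We first construct an affine scheme $C$, smooth over $T\times_XU$, and a morphism $C\to T\times_\cY U$ through which every point of $T\times_\cY U$ factors \'etale-locally. If $\cY=X$, then take an affine \'etale cover. Suppose that $\cY=S_r(F)\to\cZ$ and that $C_0$ has been constructed for $\cZ$. On $C_0$ we have two pairs $(V_1,\psi_1)$ and $(V_2,\psi_2)$, and we must parametrize the invertible lifts of $\psi_1$ through $\psi_2$. The fiber $K$ of $\psi_2$ lies in degrees $\leq0$, so some lift $g_0$ exists. Choose $\Orb^m\to K$ surjective on $H^0$. After any affine base change, every lift is homotopic to $g_0+u$ for some $u\colon V_1\to\Orb^m$. Invertibility of $g_0+u$ defines an open subscheme of the vector bundle $\SHom(V_1,\Orb^m)$. Let $C$ be an affine Zariski cover of it.

Now let $M\subseteq N_U$ be coherent. Let $N^M_T\subseteq N_T$ consist of the sections whose pullback to $T'$ lies in the image of the pullback of $M$, for all morphisms of smooth points $T\leftarrow T'\to U$. This is functorial in $T$. It suffices to test $T'=C$, so
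\[
N^M_T=\ker\bigl(N_T\to (N_U/M)|_C\bigr).
\]
This commutes with smooth base change $T_1\to T$, because $T_1\times_TC$ serves as $C$ for $T_1$. Thus $N^M$ is a quasi-coherent subsheaf of $N$. It is coherent since $N^M_U\subseteq M$. The displayed formula shows that $N$ is the union of the $N^M$.
\end{proof}

\section{The case of towers over a basic stack}\label{S:basic}

In this section we show that towers over a basic stack can be replaced by algebraic ones. We then reduce Theorem~\ref{T:main} to a factorization problem.

\begin{proposition}\label{P:dominate}
Let $\cY$ be a tower over a basic stack $B$, and let $n\geq1$. There exist a basic stack $B'$ that is a tower over $B$, and a Zariski gerbe $B'\to\tau_n(\cY/B)$ over $B$. If $\cY$ is minimal at a point of $B$, then so is $B'$.
\end{proposition}
\begin{proof}
We use induction on the length of the tower, for all $n$ at once. Length zero is trivial, so let $\cY=S_r(F)\to\cZ$ and put $\overline{\cZ}=\tau_{n+1}(\cZ/B)$.

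Let $\cM_n(T)\subseteq\cM(T)$ be the space of objects with cohomology in degrees $[-n,0]$. With the pullbacks $\tau^{\geq-n}\LDERF g^*$, these form an $(n+1)$-truncated higher stack. Hence $\tau^{\geq-n}F\colon\cZ\to\cM_n$ factors through a morphism $\overline{F}\colon\overline{\cZ}\to\cM_n$. Define $S_r(\overline{F})\to\overline{\cZ}$ in the same way as for complexes. In the composition
\[
\cY\to S_r(\overline{F})\times_{\overline{\cZ}}\cZ\to S_r(\overline{F}),
\]
the first morphism is $(n+1)$-connective, since $\Map(V,F_T)\to\Map(V,\tau^{\geq-n}F_T)$ is the $n$-truncation for affine $T$. The second is a base change of $\cZ\to\overline{\cZ}$. So $\cY$ and $S_r(\overline{F})$ have the same $n$-truncation over $B$, and we obtain a Zariski gerbe $S_r(\overline{F})\to\tau_n(\cY/B)$.

By induction, there is a Zariski gerbe $B_1\to\overline{\cZ}$ with $B_1$ basic and a tower over $B$. Flat pullback is t-exact, so by smooth descent the morphism $B_1\to\cM_n$ is given by an object $E\in\DQCOH(B_1)$ with coherent cohomology in degrees $[-n,0]$. Since $B_1$ is quasi-compact with affine diagonal, $\DCAT^+(\QCOH(B_1))\to\DQCOH^+(B_1)$ is an equivalence \cite[Thm.~C.1]{HNR}. By the resolution property, $E$ is therefore represented by a complex of vector bundles $\cdots\to E^{-1}\to E^0$.

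Let $E'=[E^{-1}\to E^0]$. The cone of $E'\to E$ lies in degrees $\leq-2$, and this persists under pullback. So for every point $T$ of $B_1$, the map $E'_T\to\overline{F}_T$ is bijective on $H^0$ and surjective on $H^{-1}$. It follows that the first morphism in
\[
B':=S_r(E')\to S_r(\overline{F})\times_{\overline{\cZ}}B_1\to S_r(\overline{F})\to\tau_n(\cY/B)
\]
is a Zariski gerbe. So are the other two. The stack $B'$ is open in the stack $[\SHom(V,E^0)/\SHom(V,E^{-1})]$ over $B_1\times B\GL_r$, so it is basic by Lemma~\ref{L:vbstack}. Neither $r$ nor $H^0$ has changed, which gives the remaining assertions.
\end{proof}

\begin{corollary}\label{C:graph}
Let $X$ be an algebraic stack. If some tower $\cY\to X$ factors through a basic stack $B$, then there is a special gerbe $Y\to X$ with $Y$ basic.
\end{corollary}
\begin{proof}
Put $\cG=\tau_1(\cY/X)$, which is a Zariski gerbe over $X$. Since $B\to X$ is $1$-truncated, $\cY\to B$ factors through an $X$-morphism $\phi\colon\cG\to B$. Apply Proposition~\ref{P:dominate} to the tower $\cY\times_XB$. We obtain a basic stack $B'$ and a Zariski gerbe $B'\to\cG\times_XB$. Define $Y$ by the left square in the following diagram, in which both squares are cartesian:
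\[
\xymatrix@C+10pt{
Y\ar[r]\ar[d] & \cG\ar[r]^-{\phi}\ar[d]^{(\mathrm{id},\phi)} & B\ar[d]^{\Delta_{B/X}}\\
B'\ar[r] & \cG\times_XB\ar[r]^-{\phi\times\mathrm{id}} & B\times_XB.}
\]
The left square shows that $Y\to\cG$, and hence $Y\to X$, is a Zariski gerbe. The outer rectangle shows that $Y$ is an algebraic stack of finite presentation.

The composition of $\Delta_{B/X}$ with $B\times_XB\to B\times B$ is affine. The latter morphism is representable, so its diagonal is a monomorphism and thus quasi-affine. Hence $\Delta_{B/X}$ is quasi-affine. Therefore $Y$ is quasi-affine over $B'$, so it is basic.
\end{proof}

\section{The general case}\label{S:general}

We now construct the factorization required by Corollary~\ref{C:graph}. Fix an algebraic stack $X$. A \emph{stage} is a morphism $\phi\colon\cY\to B$ from a tower over $X$ to a basic stack. We do not assume that $B$ maps to $X$. For example, $X\to\spec k$ is a stage. A \emph{refinement} of $\phi$ is a stage $\cY'\to B'$, where $\cY'\to\cY$ prolongs the tower, together with a compatible morphism $B'\to B$.

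We say that an assertion holds \emph{eventually} if it holds after pulling back all the data to some refinement. The assertions below are stable under further refinement, so finitely many of them can be arranged in succession. All our refinements are composed of three elementary ones.
\begin{enumerate}
\item[(R1)] A coherent sheaf on $\cY$ is eventually a quotient of $\phi^*V$ for a vector bundle $V$ on $B$. Use Lemma~\ref{L:qcoh}(1) and replace $B$ by $B\times B\GL_r$.
\item[(R2)] If $V$ and $V'$ are vector bundles on $B$, then a map $\phi^*V\to\phi^*V'$ eventually comes from $B$. Replace $B$ by the total space of $\SHom(V,V')$.
\item[(R3)] A map $V\to V'$ whose pullback to $\cY$ is zero (resp.\ surjective) is eventually zero (resp.\ surjective). Replace $B$ by a closed (resp.\ open) substack.
\end{enumerate}
In (R2) and (R3), the lift of $\phi$ is provided by Lemma~\ref{L:kan}.

\begin{lemma}\label{L:sections}
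Let $\phi\colon\cY\to B$ be a stage and let $N$ be a quasi-coherent sheaf on $B$.
\begin{enumerate}
\item If $M$ is coherent and $u\colon M\to N$ satisfies $\phi^*u=0$, then eventually $u=0$.
\item Every global section of $\phi^*N$ eventually comes from a section of $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume that $M=V$ is a vector bundle. Choose an exact sequence $\bigoplus E'_j\to\bigoplus E_i\to N\to0$, where the $E_i$ and $E'_j$ are vector bundles and $u$ is one of the maps $E_i\to N$. On a chart, the summand $V$ lies in the image of a finite subsum $E'$ of $\bigoplus E'_j$. Choose a finite subsum $E$ of $\bigoplus E_i$ that contains $V$ and the image of $E'$. The coherent sheaf $\phi^*V\times_{\phi^*E}\phi^*E'$ on $\cY$ surjects onto $\phi^*V$. By (R1)--(R3), there are eventually a vector bundle $V'$ on $B$, a surjection $V'\to V$ and a map $V'\to E'$ that induce the same map to $E$. Hence $u=0$.

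(2) The section $s$ lies in the image of $\phi^*E$ for some vector bundle $E\to N$. So the coherent sheaf $\Orb\times_{\phi^*N}\phi^*E$ surjects onto $\Orb$. By (R1)--(R3), there are eventually a surjection of vector bundles $a\colon V'\to\Orb_B$ and a map $b\colon V'\to N$ with $\phi^*b=s\cdot\phi^*a$. By (1), $b$ eventually vanishes on $\ker a$. It then induces the required section.
\end{proof}

A representable morphism $Z\to B$ gives a $\cY$-space $Z_\cY$, with $Z_T=Z\times_BT$. If $Z\to B$ is affine, then we also write $\Orb_Z$ for the corresponding algebra on $B$. A \emph{cover} of $Z$ is an affine, smooth and surjective morphism $Z'\to Z$.

\begin{lemma}\label{L:morphisms}
Let $\cY\to B$ be a stage and let $Z\to B$ be affine.
\begin{enumerate}
\item If $Z^\circ\subseteq Z$ is locally closed and $Z^\circ_\cY=Z_\cY$, then eventually $Z^\circ=Z$.
\item If $E\to Z$ is quasi-affine, then every section of $E_\cY\to Z_\cY$ eventually comes from a section of $E\to Z$.
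\item Two morphisms from $Z$ to an algebraic space that agree on $Z_\cY$ eventually agree.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $Z^\circ$ is open with closed complement $C$, then apply Lemma~\ref{L:sections}(1) to $\Orb_B\to\Orb_C$. If it is closed, then apply it to a coherent subsheaf of $\Orb_Z$ that generates the ideal. The general case follows from these two.

(2) There is an immersion $E\to Z\times_B\spec\Sym V$ for some vector bundle $V$ on $B$. The given section defines a section of $\phi^*(V^\vee\otimes\Orb_Z)$, which eventually comes from $B$ by Lemma~\ref{L:sections}(2). Now apply (1) to the preimage of $E$ in $Z$.

(3) The equalizer is a monomorphism to $Z$. By (2) it eventually has a section.
\end{proof}

We say that a morphism of $\cY$-spaces $Q\to Z_\cY$ is \emph{eventually split} if eventually there is a cover $Z'\to Z$ such that $Z'_\cY\to Z_\cY$ factors through $Q$.

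\begin{lemma}\label{L:qaff}
Let $\cY\to B$ be a stage and let $Z\to B$ be affine. Every smooth, surjective and quasi-affine morphism $Q\to Z_\cY$ is eventually split.
\end{lemma}
\begin{proof}
We first reduce to the affine case, by Jouanolou's device. The rings $\Gamma(Q_T,\Orb)$ form a quasi-coherent sheaf on $\cY$. Let $\overline{Q}_T$ be their spectra, which need not be of finite type. The radical ideals of the complements $\overline{Q}_T\setminus Q_T$ form a quasi-coherent subsheaf. By Lemma~\ref{L:qcoh}(2) and (R1), there is eventually a map $a$ from a vector bundle to this subsheaf whose non-vanishing locus in $\overline{Q}$ is $Q$. The scheme of vectors $v$ over $\overline{Q}_T$ with $a(v)=1$ is affine, and it is an affine space bundle over $Q_T$. So we may assume that every $Q_T$ is affine.

By Lemma~\ref{L:qcoh}(2) and (R1) again, there is eventually a closed immersion $Q\to P_\cY$, where $P=Z\times_B\spec\Sym V_0$. Since $P_U$ is noetherian for a chart $U$, in the same way there is eventually an exact sequence on $\cY$ of the form
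\[
\phi^*(\Orb_P\otimes V_2)\xrightarrow{d_2}\phi^*(\Orb_P\otimes V_1)\xrightarrow{d_1}\phi^*\Orb_P\to\Orb_Q\to0.
\]
Here the $V_i$ are vector bundles on $B$. By Lemma~\ref{L:sections}, we may assume that $d_1$ and $d_2$ are defined on $P$ and satisfy $d_1d_2=0$ there. Let $Z'\subseteq P$ be the zero locus of $d_1$. Then $Z'_\cY=Q$.

Let $q\in Q_U$ have image $z\in|Z'|$, and let $c$ be the codimension at $q$ of the regular immersion $Q_U\to P_U$. The fiber of $\operatorname{coker}d_2$ at $q$, and hence at $z$, has dimension $c$. This cokernel surjects onto the ideal of $Z'$. So locally at $z$, the stack $Z'$ is cut out of $P$ by $c$ equations. The fiber of $Z'\to Z$ through $z$ is smooth of codimension $c$ at $z$, because this is true for $Q_U\to Z_U$ at $q$. By the Jacobian criterion, $Z'\to Z$ is smooth at $z$.

Lemma~\ref{L:morphisms}(1), applied to the smooth locus in $Z'$, shows that $Z'\to Z$ is eventually smooth. Applied to the open image, it shows that $Z'\to Z$ is eventually surjective.
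\end{proof}

The next proposition is where affine stabilizers are used. A morphism from a $\cY$-space to an algebraic stack means a compatible system of morphisms.

\begin{proposition}\label{P:split}
Let $\cY\to B$ be a stage and let $Z\to B$ be affine. Let $X'$ be an algebraic stack with affine stabilizers, and let $U'\to X'$ be a smooth surjection from an affine scheme. For every morphism $Z_\cY\to X'$, the projection $Q=Z_\cY\times_{X'}U'\to Z_\cY$ is eventually split.
\end{proposition}
\begin{proof}
By \cite[Prop.~2.6]{HR15}, there are closed substacks $\emptyset=X_0\subseteq\dots\subseteq X_l$ of $X'$ with $|X_l|=|X'|$ and each $X_i\setminus X_{i-1}$ basic. Every nilpotent thickening of such a stratum has affine diagonal, and subschemes of $U'$ are quasi-affine. Hence $U'\to X'$ is quasi-affine over each thickened stratum.

The ideal of $X_i$ generates an ideal of $\phi^*\Orb_Z$. By Lemma~\ref{L:qcoh}(2), (R1) and Lemma~\ref{L:sections}(2), this is eventually generated by a map $V_i\to\Orb_Z$ from a vector bundle on $B$. After replacing $Z$ by a cover, we may assume that the $V_i$ are trivial on $Z$. List the resulting generators for $X_{l-1},\dots,X_0$, in this order. We obtain functions $f_1,\dots,f_e$ on $Z$ such that the following holds for every smooth point $T$.
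\begin{enumerate}
\item[($*$)] The $f_j$ have no common zero on $Z_T$. For each $j$, the morphism $Q_T\to Z_T$ is quasi-affine over every subscheme supported in $V(f_1,\dots,f_{j-1})\setminus V(f_j)$.
\end{enumerate}

We show by induction on $e$ that every smooth surjection $Q\to Z_\cY$ satisfying ($*$) is eventually split. If $e=0$, then $Z_\cY$ is empty. Otherwise put $f=f_1$. Choose a chart $U$, and let $c$ be the integer that Lemma~\ref{L:dilatation} attaches to $Q_U\to Z_U$ and $f$. Over $Z_1=V(f^{4c})\subseteq Z$, condition ($*$) holds for $f_2,\dots,f_e$. So eventually there is a cover $Z_1'\to Z_1$ over which $Q$ has a section.

Next we find a cover $Z'\to Z$ such that $Z'\times_ZZ_1\to Z_1$ factors through $Z_1'$. Choose a cover $S\to Z$ with $S$ an affine scheme. The morphism $Z_1'\to Z_1$ has a section over an affine \'etale cover of $S\times_ZZ_1$. This \'etale cover extends to an affine \'etale $S$-scheme $S'$. Take $Z'=S'\amalg S_f$.

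We now have compatible sections $\sigma_T$ of $Q$ over $V(f^{4c})\subseteq Z'_T$. The dilatations $D_c(\sigma_T)$ of Appendix~\ref{A:dil} form a $\cY$-space $D$, with a morphism $D\to Q\times_{Z_\cY}Z'_\cY$. By Remark~\ref{R:local}, applied to the tower on which $U$ was chosen, the scheme $Z'_T$ is flat over $Z_U$ smooth-locally on $T$. So Lemma~\ref{L:dilatation} shows that $D\to Z'_\cY$ is smooth, surjective and quasi-affine. By Lemma~\ref{L:qaff} it is eventually split, and hence so is $Q\to Z_\cY$.
\end{proof}

\begin{proposition}\label{P:descend}
Let $\cY\to B$ be a stage, let $Z\to B$ be affine, and let $X'$ be an algebraic stack with affine stabilizers. Every morphism $h\colon Z_\cY\to X'$ is eventually isomorphic to one that comes from a morphism $Z\to X'$.
\end{proposition}
\begin{proof}
Choose a smooth surjection $U'\to X'$ from an affine scheme. By Proposition~\ref{P:split}, there is eventually a cover $Z'\to Z$ such that $h$ lifts to a morphism $Z'_\cY\to U'$. By Lemma~\ref{L:morphisms}(2), this lift eventually comes from a morphism $a\colon Z'\to U'$. Put $Z''=Z'\times_ZZ'$.

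Suppose first that $X'$ is an algebraic space. The two induced morphisms $Z''\to X'$ agree on $Z''_\cY$, so they eventually agree by Lemma~\ref{L:morphisms}(3). Then $Z'\to X'$ descends to $Z$.

In general, let $R=U'\times_{X'}U'$, with projections $s$ and $t$. The descent datum of $h$ is a morphism $Z''_\cY\to R$. As $R$ is an algebraic space, this eventually comes from a morphism $b\colon Z''\to R$. Consider the identities $sb=a\circ\mathrm{pr}_1$ and $tb=a\circ\mathrm{pr}_2$, and the cocycle identity on $Z'\times_ZZ'\times_ZZ'$. They hold on $\cY$, so they eventually hold by Lemma~\ref{L:morphisms}(3). Then $(a,b)$ is a descent datum for a morphism $Z\to X'$, and its pullback to $\cY$ is the descent datum of $h$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{T:main}]
If (2) holds, then every stabilizer of $X$ is a quotient of a subgroup of $\GL_n$, so it is affine.

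Assume (1), and suppose first that $X$ is of finite presentation over a noetherian ring $k$. Start with the stage $X\to\spec k$. Apply Proposition~\ref{P:descend} with $Z=B$, with $X'=X$, and with $h$ given by the structure morphisms $T\to X$ of the smooth points. We obtain a stage $\cY\to B$ and a morphism $B\to X$ whose composition agrees with the projection $\cY\to X$ on smooth points. By Lemma~\ref{L:kan} the two are isomorphic. Now (2) follows from Corollary~\ref{C:graph}.

In general, $X$ is the limit of an inverse system of stacks $X_\lambda$ of finite presentation over $\Z$, with affine transition maps \cite[Thm.~A \& Cor.~C]{Rydh23}. For large $\lambda$, the stack $X_\lambda$ has affine stabilizers \cite[Thm.~2.8]{HR15}. Let $Y_\lambda\to X_\lambda$ be a special gerbe with $Y_\lambda$ basic. Then $Y_\lambda\times_{X_\lambda}X$ is a special gerbe over $X$. It is affine over $Y_\lambda$, so it is basic.
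\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:slice}]
In the construction above, the tower is prolonged only by (R1). Each time that we apply (R1) to a coherent sheaf, let $r$ be the dimension of its fiber over $x$. By Remark~\ref{R:local}, the locus in a chart where the sheaf is generated by $r$ elements is the preimage of an open neighborhood of $x$. Replace $X$ by this neighborhood and use this $r$. We obtain a factorization $\cY\to B\to X$ with $\cY$ minimal at $x$; here $B$ is replaced by the preimage of the final neighborhood. Construct $\cG$, $B'$ and $Y$ as in Corollary~\ref{C:graph}. Let $y\in Y(k)$ lie over $x$, and let $N$ be the kernel of $G_y\to G_x$. By Lemma~\ref{L:special}, $N$ is smooth and connected.

Fix a prime $\ell$ that is invertible in $k$. Consider the space of $k$-points of the fiber of a tower, over a point at which the tower is minimal. It is an iterated fibration with connected fibers, whose homotopy groups are the $k$-vector spaces $\Hom(H^0F,H^{-i}F)$ for $i\geq1$. By induction and the long exact sequence, its higher homotopy groups are $\Z[1/\ell]$-modules and its fundamental group has no $\ell$-torsion.

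Evaluation at $\spec k$ commutes with truncation. So the fiber of $\cG(k)\to X(k)$ over $x$ is $1$-truncated, and its fundamental group has no $\ell$-torsion. The group $N(k)$ maps to this fundamental group. The kernel is the fundamental group of a fiber of $Y(k)\to\cG(k)$, which is also a fiber of $B'(k)\to(\cG\times_XB)(k)$. It therefore embeds in the fundamental group of a fiber of $B'(k)\to B(k)$, over a point at which the tower $B'$ is minimal. Hence $N(k)$ has no $\ell$-torsion. So $N$ contains no non-trivial torus, and it is unipotent.

Write $Y=[W/\GL_n]$. Choose $w\in W(k)$ over $y$, and let $H=G_y$ be its stabilizer. The morphism $[W/H]\to Y$ is smooth, with fiber $\GL_n/H$. Its composition with the gerbe $Y\to X$ has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:groups}]
For (1), we may assume that $S$ is affine. Let $Y\to B_SG$ be a special gerbe with $Y=[W/\GL_n]$ basic. Zariski-locally on $S$, the trivial torsor lifts to some $y\in Y(S)$, and further to $W$. Since $Y\to S$ is a gerbe, $G'=\Aut(y)$ is flat and of finite presentation. It is a closed subgroup of $\GL_{n,S}$ because $W$ is separated. The homomorphism $G'\to G$ is surjective, and Lemma~\ref{L:special} describes its kernel.

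For (2), a full and essentially surjective functor between groupoids is bijective on isomorphism classes, and $\GL_n$-torsors over a local ring are trivial.
\end{proof}

\appendix

\section{Deep dilatations are quasi-affine}\label{A:dil}

This appendix treats a variant of the dilatations of \cite[\S3.2]{BLR} in which the function may be a zero divisor. The estimate in the proof is in the spirit of Elkik's approximation theorem \cite{Elkik}.

Let $S$ be a noetherian affine scheme, let $f$ be a function on $S$, and let $Q\to S$ be a smooth algebraic space of finite presentation. Let $c\geq1$, and let $\sigma\colon V(f^{4c})\to Q$ be a section over the closed subscheme $V(f^{4c})\subseteq S$.

As $Q$ need not be separated, $\sigma$ need not be a closed immersion, but it is unramified. By \cite[Thm.~1.2]{Rydh11}, it factors as a closed immersion $V(f^{4c})\to E$ followed by a finitely presented \'etale morphism $E\to Q$ that maps the open complement isomorphically onto $Q$. This factorization is unique up to unique isomorphism, and it commutes with base change.

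Let $J\subseteq\Orb_E$ be the ideal of $V(f^{4c})$. The \emph{dilatation} $D_c(\sigma)$ is the closed subspace of $\spec_E\Sym J$ that parametrizes linear forms $\lambda$ on the pullback of $J$ such that
\[
f^{2c}\lambda(j)=j\quad\text{for all local sections $j$ of $J$},\qquad \lambda(f^{4c})=f^{2c}.
\]
It is functorial for base change on $S$, and it commutes with flat base change. Where $f$ is invertible, $D_c(\sigma)\to Q$ is an isomorphism.

\begin{lemma}\label{L:dilatation}
Suppose that $Q\to S$ is surjective and that $Q_f$ is quasi-affine. Then there is an integer $c\geq1$ with the following property. For every flat morphism of noetherian affine schemes $S'\to S$, and every section $\sigma$ of $Q\times_SS'$ over $V(f^{4c})\subseteq S'$, the morphism $D_c(\sigma)\to S'$ is smooth, surjective and quasi-affine.
\end{lemma}
\begin{proof}
Choose functions $g_1,\dots,g_m$ on $Q$ that define an immersion $Q_f\to\A^m_{S_f}$. Choose $c$ such that
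\[
f^c\,\Omega_{Q/S}\subseteq\textstyle\sum_i\Orb_Q\,dg_i\qquad\text{and}\qquad\Ann_{\Orb_S}(f^c)=\Ann_{\Orb_S}(f^{c+1}).
\]
Both conditions persist under flat base change, so we may assume that $S'=S$. Put $D=D_c(\sigma)$.

\'Etale-locally near $V(J)$, there are \'etale coordinates $y_1,\dots,y_d$ on $E$ over $S$ such that $J=(f^{4c},y_1,\dots,y_d)$. The relations between these generators are spanned by the Koszul relations and the annihilator of $f^{4c}$. If $y_i=f^{2c}z_i$, then the assignment $\lambda(f^{4c})=f^{2c}$, $\lambda(y_i)=z_i$ respects all of them, because $\Ann(f^{4c})=\Ann(f^{2c})$. So locally $D$ is the base change of the \'etale morphism $E\to\A^d_S$ along $z\mapsto f^{2c}z$. Away from $V(J)$, we have $D=E_f$. Hence $D\to S$ is smooth.

The restriction $D_0$ of $D$ to $V(f)$ parametrizes linear forms on
\[
J/\bigl(J^2+(f^{4c})\bigr)=\sigma^*\Omega_{Q/S}.
\]
So it is a vector bundle over $V(f)$. As $D_f=Q_f$, it follows that $D\to S$ is surjective.

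We claim that every section $\omega$ of $\sigma^*\Omega_{Q/S}$, viewed as a linear function on $D_0$, extends to $D$. After subtracting functions on $S$, we may assume that the $g_i$ lie in $J$. By the choice of $c$, some $\Orb_S$-linear combination $g$ of the $g_i$ has class $f^c\omega$. \'Etale-locally on $E$, choose $y\in J$ with class $\omega$. Then $g-f^cy$ lies in $J^2+(f^{4c})$, which $\lambda$ maps into $f^{2c}\Orb_D$. So locally there is a function $h$ on $D$ with
\[
f^ch=\lambda(g),\qquad h\equiv\lambda(y)\pmod{f^c}.
\]
The second condition does not depend on the choice of $y$. Two solutions differ by a section of $f^c\Orb_D\cap\Ann_{\Orb_D}(f^c)$, which is zero because $D$ is flat over $S$. The local solutions therefore glue, and this proves the claim.

Finitely many such functions, together with the $g_i$, define a morphism $D\to\A^{m'}_S$ that is an immersion over $V(f)$ and over $S_f$. Its non-empty fibers are isomorphisms, so it is a monomorphism of finite type. Hence it is quasi-affine.
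\end{proof}

\section{An application to compact generation}\label{A:cg}

In characteristic zero, perfect complexes can be pushed forward along the gerbe of Theorem~\ref{T:main}, one stratum at a time.

\begin{corollary}\label{C:cg}
If $X$ is an algebraic stack with affine stabilizers, of finite presentation over a field of characteristic zero, then $\DQCOH(X)$ is compactly generated.
\end{corollary}
\begin{proof}
Let $\pi\colon Y\to X$ be a special gerbe with $Y$ basic. Both stacks have finite cohomological dimension \cite[Thm.~1.4.2]{DG}. So their perfect complexes are compact, and $\RDERF\pi_*$ has finite amplitude and satisfies the projection formula \cite{HR17}.

By noetherian induction, we can stratify $X$ so that, smooth-locally on each reduced stratum, the band is an extension of a reductive group scheme by an iterated extension of copies of $\Ga$. Over such a stratum, $\RDERF\pi_*$ preserves coherence.

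The $\infty$-category $\DQCOH(X)$ is dualizable \cite[Thm.~4.3.1]{DG}. If a dualizable category has a localization with colimit-preserving right adjoint, and both the kernel and the quotient are compactly generated, then it is compactly generated \cite[\S3]{Efimov}. By induction on the number of strata, it therefore suffices to show that the complexes supported on a closed stratum $Z$ are generated by perfect complexes.

The complexes on $Y$ supported on $\pi^{-1}(Z)$ are generated by perfect complexes $P$ with support there \cite[Thm.~B \& \S4]{HR17}. Each $\RDERF\pi_*(P^\vee)$ has finite Tor-amplitude by the projection formula, and coherent cohomology by d\'evissage. So it is perfect, and it is supported on $Z$. Suppose that $M$ is supported on $Z$ and is right orthogonal to all shifts of the duals of these complexes. Then
\[
\RDERF\!\Hom(P,\pi^*M)=\RDERF\Gamma\bigl(X,\RDERF\pi_*(P^\vee)\otimes M\bigr)=0
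\]
for every $P$. So $\pi^*M=0$, and $M=0$ by faithful flatness.
\end{proof}

\end{document}
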